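\documentclass[11pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,booktabs,float}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\Spine}{\mathsf{Spine}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eu}{\mathrm{e}}

\title{Secretary, Prophet, and Stochastic Probing:\\ Tight Bounds for All Subadditive Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
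\maketitle

\begin{abstract}
We give bounds that are tight up to constant factors for the Secretary Problem, Prophet Inequality, and Stochastic Probing with $n$ elements, arbitrary downward-closed constraints, and an arbitrary subadditive objective, monotone or not.

For the Secretary Problem we give an $O(\log n)$-competitive algorithm. Rubinstein and Singla obtained this ratio for XOS objectives, and Zhang showed that it is optimal already for additive ones. For monotone subadditive objectives the best known ratio was $O(\log^2 n)$.

For Stochastic Probing we show that the adaptivity gap is $\Theta(\log^2 n/\log\log n)$. The lower bound holds for additive objectives and improves that of Rubinstein and Singla. The upper bound improves the $O(\log^3 n)$ bound of Li, Liu, and Zhang. The same answer holds for Prophet Inequality, and for these two problems we also determine the optimal dependence on the rank.
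\end{abstract}

\section{Introduction}

This paper concerns three classical models in which an algorithm chooses a feasible set out of $n$ elements without knowing their values in advance. We describe them informally here and define them in the technical sections.

\textbf{Secretary Problem.} An adversary fixes the values, and the elements are presented in \emph{random order}. Each must be accepted or rejected on the spot.

\textbf{Prophet Inequality.} Decisions are again made on the spot, but the order is \emph{adversarial} and the values are independent draws from known distributions.

\textbf{Stochastic Probing.} An \emph{outer} constraint limits which independent random values may be inspected, and an \emph{inner} constraint limits which inspected elements may be kept. The \emph{adaptivity gap} is the ratio between the best adaptive and the best non-adaptive way of inspecting.

For general downward-closed constraints, Rubinstein and Singla~\cite{RS26} determined all three answers up to $\mathrm{poly}(\log\log n)$ factors for additive and XOS objectives. Zhang~\cite{Zha26} then found the exact orders for the two online problems with additive objectives. Two gaps remained. The adaptivity gap was known only up to a factor of $\log\log n$. For \emph{subadditive} objectives, for which these problems were studied in~\cite{RS17,GNS17,LLZ25}, all three upper bounds were larger by about a factor of $\log n$. That factor is the cost of replacing a subadditive function by an XOS function~\cite{Dob07}, and it is unavoidable for such a replacement~\cite{BR11}.

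\begin{quote}
\textbf{Main Question:} What is the exact order of the adaptivity gap, and is any of the three problems harder for subadditive objectives than for additive ones?
\end{quote}

\subsection{Our Contributions}

We answer both parts. In each problem, subadditive objectives are only a constant factor harder than additive ones in the worst case, and monotonicity is not needed. Table~\ref{tab:bounds} summarizes the bounds. Throughout, $L:=\ln n/\ln\ln n$, and the \emph{rank} of a constraint is the size of its largest feasible set.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lcccc}
\toprule
 & Previous & \multicolumn{2}{c}{Previous upper bound} & This paper\\
 & lower bound & additive & monotone subadditive & (subadditive)\\
\midrule
Secretary & $\log n$ \cite{Zha26} & $\log n$ \cite{RS26} & $\log^2 n$ \cite{RS26,Dob07} & $\Theta(\log n)$\\
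Probing & $L^2$ \cite{RS26} & $L\log n$ \cite{LLZ25} & $\log^3 n$ \cite{LLZ25} & $\Theta(L\log n)$\\
Prophet & $L\log n$ \cite{Zha26} & $L\log n$ \cite{Zha26} & $\log^3 n$ \cite{RS17} & $\Theta(L\log n)$\\
\bottomrule
\end{tabular}
\caption{Bounds in terms of $n$, up to constant factors.}
\label{tab:bounds}
\end{table}

\paragraph{Random order --- Secretary Problem.} Our main result extends the secretary theorem of~\cite{RS26} from XOS to all subadditive objectives with no asymptotic loss.

\begin{theorem}[Informal Theorem~\ref{thm:sec}]
The Secretary Problem with any downward-closed constraint and any subadditive objective has an $O(\log n)$-competitive algorithm.
\end{theorem}

This is optimal: Zhang~\cite{Zha26} constructs additive instances with $n$ elements on which every algorithm loses a factor $\Omega(\log n)$ in random order.

\paragraph{Adaptive order --- Stochastic Probing.} We improve both sides of the adaptivity gap, and the two sides meet for every rank.

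\begin{theorem}[Informal Theorems~\ref{thm:lower} and~\ref{thm:upper}]
For all $1\le r\le n$, the worst adaptivity gap with subadditive objectives and inner constraints of rank at most $r$ is $\Theta(L\log(1+r/L))$. The lower bound holds for additive objectives. In particular, with no restriction on the rank the gap is $\Theta(\log^2 n/\log\log n)$.
\end{theorem}

\paragraph{Adversarial order --- Prophet Inequality.} The same instance and the same algorithm settle the third problem. The additive case with unrestricted rank is due to Zhang~\cite{Zha26}.

\begin{theorem}[Informal Theorems~\ref{thm:lower} and~\ref{thm:upper}]
For all $1\le r\le n$, the optimal competitive ratio for Prophet Inequality with subadditive objectives and constraints of rank at most $r$ is $\Theta(L\log(1+r/L))$.
\end{theorem}

We do not determine how the secretary ratio depends on the rank. As in the earlier work, our algorithms are not computationally efficient.

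\subsection{Related Work}

\textbf{Secretary and Prophet Inequality.} Babaioff, Immorlica, and Kleinberg~\cite{BIK07} introduced general downward-closed constraints and proved an $\Omega(L)$ lower bound. Rubinstein~\cite{Rub16} obtained ratio $O(\log n)$ for binary values and $O(\log n\log r)$ for additive objectives. Rubinstein and Singla~\cite{RS17} obtained $O(\log n\log^2 r)$ for monotone subadditive objectives. In~\cite{RS26} they formulated the \emph{Big-Decisions-First Principle}, that large values should be handled before small ones, and used it for an $O(\log n)$ XOS secretary algorithm and an $\Omega(L^2)$ prophet lower bound. Besides the bounds in Table~\ref{tab:bounds}, Zhang~\cite{Zha26} proved an $O(L)$ prophet inequality for binary values and settled the free-order model. Tight bounds in terms of the number of maximal feasible sets appear in~\cite{ZZ26}.

\textbf{Stochastic Probing.} The model is due to Gupta and Nagarajan~\cite{GN13}. Gupta, Nagarajan, and Singla~\cite{GNS17} proved a constant gap for submodular objectives and conjectured a polylogarithmic gap for subadditive ones. Li, Liu, and Zhang~\cite{LLZ25} proved the conjecture. They also showed that the gap is $\Theta(L)$ for binary XOS objectives and $O(L\log n)$ for monotone norms.

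\section{Technical Overview}

\textbf{Prior Approach.} The secretary algorithm of~\cite{RS26}, building on~\cite{Rub16}, accepts an element when it combines well with the earlier selections and with a sample. Selections overfit the sample, and a union bound shows that each one spoils about $\log n$ sample elements. The algorithm can therefore collect a $q\approx1/\log n$ fraction of a planned set. Handling values in decreasing order ensures that the spoiled elements are no larger than the selection that spoiled them.

\textbf{Challenge in Going Beyond XOS.} Elements now have no individual values to sort by. Moreover, the spoiled elements are not random, and a subadditive function can be very sensitive to which elements are lost. For example, let $f(S)$ be the least number of complements of hyperplanes needed to cover $S\subseteq\mathbb{F}_2^k\setminus\{0\}$. The whole set has value $k$, yet a set containing half of the elements has value $1$.

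\textbf{Core Observation: The Two Logarithms Add.} Suppose that a process tosses a coin of bias $q$ for each element of $O$ with constant probability, and keeps the heads. The events that elements are skipped may be correlated arbitrarily. After $O(1/q+\log n)$ repetitions, \emph{every} element has had the chance to toss about $1/q$ coins. The outputs can then be made to partition a uniformly random half of $O$, whose expected value is at least $f(O)/2$. So one repetition is worth $f(O)/O(1/q+\log n)$. When $q\approx1/\log n$, the logarithm due to subadditivity is free.

\subsection{Secretary Algorithm}

We replace value classes by \emph{prices}. There are $O(\log n)$ phases with thresholds $\theta_1>\theta_2>\cdots$ that halve each time. A dynamic program rehearses the remaining phases on the sample. In phase $j$ it charges $\theta_j/12$ for each selection and credits at most $\theta_j$ for the resulting gain. The algorithm accepts a real element exactly when the rehearsal would profit from it. The cap limits the damage from overfitting, and the charge pays for that damage in all later phases. This is our form of Big-Decisions-First. To carry the potential from one phase to the next we use the two samples and the correlation inequality of~\cite{RS26}.

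It remains to show that the rehearsal is valuable. Call an element \emph{blocked} if its gain exceeds the cap. We want to schedule each element just before the phase in which it becomes likely to be blocked. It then tosses its coin with constant probability, and the credit it earns when blocked covers its charge. Blocking depends on the schedules of the other elements, so we obtain the schedule as a fixed point. A different fixed-point argument was used for subadditive combinatorial auctions by Correa and Cristi~\cite{CC23}.

\subsection{Hardness for Stochastic Probing and Prophet Inequality}

As in~\cite{RS26}, feasible sets are paths in a tree whose edges reuse elements according to a tree code~\cite{Sch96}, and one may probe a caterpillar around a path. Their tree has $L$ value scales, and we need $\log n$ of them. Zhang's prophet lower bound~\cite{Zha26} achieves this with a code whose overlaps are summable over the scales that follow the first disagreement. He obtains the remaining factor $L$ separately, from groups of elements. For probing we build a single tree code with both effects. Its symbol at depth $m$ hashes the prefixes of lengths $m,m/16,m/16^2,\dots$, using geometrically fewer bits for the shorter prefixes.

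\subsection{Matching Upper Bounds}

Dobzinski's argument~\cite{Dob07} bounds a subadditive function by a sum of logarithmically many binary XOS functions, one for each price. These functions are already binary, so no further bucketing by value is needed. It then suffices to lose $O(L)$ on binary instances. This is known for Bernoulli elements~\cite{LLZ25,Zha26}. We give one short proof that covers both problems and arbitrary finite outcome spaces.

\section{Brief Preliminaries}

We write $A+e$ for $A\cup\{e\}$ and $f(e)$ for $f(\{e\})$. A set function $f\ge0$ is \emph{subadditive} if $f(\emptyset)=0$ and $f(S\cup T)\le f(S)+f(T)$ for all disjoint $S,T$. We assume that $n$ is larger than a suitable absolute constant. We use four standard results.
\begin{itemize}
\item \textbf{Harris}~\cite{Har60}. For independent bits, conditioning on an increasing event does not raise the probability of a decreasing event.
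\item \textbf{McDiarmid}~\cite{McD89}. If a function $\phi$ of $m$ independent variables changes by at most $c$ when one variable changes, then $\Pr[\phi<\E\phi-t]\le\exp(-2t^2/(mc^2))$.
\item \textbf{Chernoff.} A binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $\eu^{-\mu/8}$.
\item \textbf{Kakutani}~\cite{Kak41}. Let $\Gamma$ map each point of a nonempty compact convex set in $\mathbb{R}^d$ to a nonempty convex subset of that set. If $\Gamma$ has a closed graph, then $x\in\Gamma(x)$ for some $x$.
\end{itemize}
All overfitting will be controlled by the following form of the union bound.

\begin{lemma}\label{lem:union}
Let $Z_S$, for $S\subseteq[m]$, be random variables with $\Pr[Z_S>x]\le\eu^{-x}$ for all $x\ge0$. (By Markov's inequality, $\E\,\eu^{Z_S}\le1$ suffices.) Then every random set $A\subseteq[m]$, however correlated with these variables, satisfies $\E Z_A\le\E|A|\cdot\ln m+2$.
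\end{lemma}

\begin{proof}
The probability that $\max_S(Z_S-|S|\ln m)$ exceeds $1+x$ is at most $\sum_Sm^{-|S|}\eu^{-1-x}=(1+1/m)^m\eu^{-1-x}\le\eu^{-x}$. So this maximum has expectation at most $2$.
\end{proof}

\section{Single-Log Algorithm for the Subadditive Secretary Problem}

\begin{defn}[Secretary Problem]
An adversary fixes a downward-closed family $\F$ on $[n]$ and a subadditive function $f$. The algorithm knows only $n$. Elements arrive in uniformly random order, and the algorithm may query $f$ and membership in $\F$ on sets of elements that have arrived. It irrevocably accepts or rejects each element on arrival, and the accepted set $\Alg$ must lie in $\F$. The benchmark is $\Opt:=\max_{S\in\F}f(S)$.
\end{defn}

\begin{theorem}\label{thm:sec}
There is an algorithm for this problem with $\E f(\Alg)=\Omega(\Opt/\log n)$.
\end{theorem}

\subsection{Preprocessing}

\paragraph{The best singleton.} Let $e^*$ maximize $f(e)$ among feasible singletons. We may assume $f(e^*)>0$, as otherwise $\Opt=0$. With probability $1/2$ we run the classical single-choice rule~\cite{Dyn63}, which earns $\Omega(f(e^*))$. Otherwise we run Algorithm~\ref{alg:sec} below.

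\paragraph{Labels.} Let $J:=\lceil\log_2n\rceil+1$. Each element is placed independently in one of the following sets:
\begin{itemize}
\item the pre-sample $I_0$, the current sample $I_1$, or the lower sample $I_2$, with probability $1/5$ each;
\item one of the real phases $R_1,\dots,R_J$, with probability $1/(5J)$ each;
\item the reserve $R_\infty$, with probability $1/5$.
\end{itemize}
Each element also gets an independent uniform key in $[0,1]$. The sets arrive in the order listed, and each set arrives by increasing key. To implement this, draw $n$ independent label--key pairs, sort them, and give the $t$-th pair to the $t$-th arrival. Since the arrival order is uniform, the elements receive independent pairs.

We fix the keys and rename the elements so that keys increase with the index. The labels remain independent, and the algorithm can compare the indices of elements that have arrived.

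\paragraph{The scale.} Let $M$ be the largest value of a feasible singleton in $I_0$. If there is none, or if $M=0$, the algorithm accepts nothing. \emph{The analysis is conditioned on $e^*\in I_0$}, which has probability $1/5$. Then $M=f(e^*)$ is deterministic, every element of a feasible set has $f(e)\le M$, and the other labels keep their distribution.

\subsection{Setting up the Algorithm}

\paragraph{Parameters.} Put
\[
\Lambda:=\ln(2n),\qquad \ell:=\lceil120\Lambda\rceil,\qquad q:=1-2^{-1/\ell},\qquad \theta_j:=2^{1-j}M\quad(j\in[J]).
\]
Then $q\le1/\ell$, $4q\le1/J$, and $\theta_J\le M/n$.

\paragraph{Rehearsing one phase.} For a real function $h$ on feasible sets, the \emph{capped gain} of $e$ in phase $j$ is
\[
\Delta^j_eh(A):=\min\Big\{\theta_j,\ \max\big\{0,\ h(A+e)-h(A)-\theta_j/12\big\}\Big\}
\]
if $e\notin A$ and $A+e\in\F$, and is $0$ otherwise. Define
\[
D^j_eh:=h+q\,\Delta^j_eh,\qquad D^j_C:=D^j_{e_1}D^j_{e_2}\cdots D^j_{e_k}\quad\text{for }C=\{e_1<\dots<e_k\}.
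\]
Thus $D^j_Ch$ is the value of a rehearsal in which the elements of $C$ are offered in order, each with probability $q$, and the final payoff is $h$. We need two properties.
\begin{description}
\item[(D1)] $D^j_Ch(A)$ depends only on the values $h(A\cup C')$ with $C'\subseteq C$ and $A\cup C'\in\F$. It is nondecreasing in each of them, and it increases by $c$ if all of them do.
\item[(D2)] For $e\notin C$ we have $0\le D^j_{C+e}h-D^j_Ch\le q\theta_j$.
\end{description}
For a single element, (D1) holds because $q\le1$ and the capped gain is a nondecreasing $1$-Lipschitz function of $h(A+e)-h(A)$. The general case follows by composition. Property (D2) follows from (D1) and $h\le D^j_eh\le h+q\theta_j$.

\paragraph{Rehearsing all remaining phases.} Let $A,C,T$ be pairwise disjoint with $A\cup C\cup T\in\F$. Here $A$ has been selected, $C$ is planned for the current phase, and $T$ is kept for later phases. Set $V_{J+1}(A,T):=f(A)$, and for $j=J,\dots,1$ set
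\begin{align*}
P_j(A,C,T)&:=\E_{C'}\Big[\big(D^j_{C'}V_{j+1}(\cdot,T)\big)(A)\Big]-\frac{q\theta_j|C|}{24},\\
V_j(A,T)&:=\max_{C\subseteq T}P_j(A,C,T\setminus C),
\end{align*}
where $C'$ is a uniformly random subset of $C$. Our potential is the value of the best plan in the lower sample:
\[
H_j(A):=\max\{V_j(A,T):\ T\subseteq I_2\setminus A,\ A\cup T\in\F\}\qquad(A\in\F).
\]
Note that $H_{J+1}=f$.

\subsection{Algorithm}

In phase $j$, a real element $e$ is evaluated against a rehearsal on the part of the current sample that follows it:
\[
\Psi_{j,e}:=D^j_{I_1\cap(e,n]}H_{j+1}.
\]

\begin{algorithm}[H]
\caption{Subadditive secretary algorithm}\label{alg:sec}
\begin{enumerate}
\item Observe and reject $I_0,I_1,I_2$. Compute $M$ and set $\Alg\leftarrow\emptyset$.
\item For $j=1,\dots,J$ and each $e\in R_j$ in order of arrival:

\qquad if $\Delta^j_e\Psi_{j,e}(\Alg)>0$, set $\Alg\leftarrow\Alg+e$.
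\item Reject $R_\infty$ and return $\Alg$.
\end{enumerate}
\end{algorithm}

The test involves only subsets of $(\Alg+e)\cup I_1\cup I_2$, so it can be carried out online. A positive gain implies $\Alg+e\in\F$, so the output is feasible.

\subsection{Analysis}

Let $A_j$ be the accepted set at the start of phase $j$. Thus $A_1=\emptyset$ and $A_{J+1}=\Alg$. The main lemma says that the initial potential is large.

\begin{lemma}[Main lemma]\label{lem:main}
Every feasible $O\subseteq I_2$ satisfies $f(O)\le32\ell\,H_1(\emptyset)+33M$.
\end{lemma}

The next two lemmas track the potential through one phase. The first moves the current part of the plan from $I_2$ to $I_1$, and the second moves it from $I_1$ to the real elements.

\begin{lemma}[Transfer]\label{lem:transfer}
$\E\big[D^j_{I_1}H_{j+1}(A_j)\big]\ge\E H_j(A_j)-3q\theta_j\big(\Lambda\E|A_j|+2\big)$.
\end{lemma}

\begin{lemma}[Single phase]\label{lem:phase}
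\[
\E H_{j+1}(A_{j+1})\ge\E\big[D^j_{I_1}H_{j+1}(A_j)\big]+\frac{\theta_j}{12}\E|A_{j+1}\setminus A_j|-2q\theta_j\big(\Lambda\E|A_{j+1}|+2\big).
\]
\end{lemma}

We first deduce the theorem and then prove the three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:sec}]
Let $a_j:=\E|A_{j+1}\setminus A_j|$. Adding Lemmas~\ref{lem:transfer} and~\ref{lem:phase} over all phases and using $\sum_j\theta_j\le2M$ gives
\[
\E f(\Alg)\ge\E H_1(\emptyset)+\frac1{12}\sum_j\theta_ja_j-5q\Lambda\sum_j\theta_j\sum_{i\le j}a_i-20qM.
\]
Since the thresholds halve, $\sum_j\theta_j\sum_{i\le j}a_i\le2\sum_i\theta_ia_i$. Also $10q\Lambda\le1/12$. Hence
\begin{equation}\label{eq:potential}
\E f(\Alg)\ge\E H_1(\emptyset)-20qM.
\end{equation}
Let $O$ be an optimal set with $e^*$ removed, so that $f(O)\ge\Opt-M$. The five sets $I_0$, $I_1$, $I_2$, $\bigcup_{j\le J}R_j$, $R_\infty$ cut $O$ into identically distributed parts. By subadditivity, $\E f(O\cap I_2)\ge f(O)/5$. Lemma~\ref{lem:main} and \eqref{eq:potential} now yield
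\[
\Opt\le M+5\big(32\ell\,\E H_1(\emptyset)+33M\big)\le160\ell\cdot\E f(\Alg)+O(M).
\]
Removing the conditioning on $e^*\in I_0$ costs a factor of $5$, and the single-choice rule earns $\Omega(M)$. As $\ell=O(\log n)$, the theorem follows.
\end{proof}

\subsection{Proof of the main lemma (Lemma~\ref{lem:main})}

Fix $I_2$. A \emph{tossing procedure} on a set $W$ repeatedly picks an element of $W$ that it has not picked before, and tosses for it a fresh coin that shows heads with probability $q$. Its choices, including when to stop, may depend on private randomness and on earlier tosses. It outputs the set of elements that showed heads.

\subsubsection{Step 1: Scheduling by a fixed point}

\begin{claim}\label{claim:toss}
For every feasible $W\subseteq I_2$ there is a tossing procedure that tosses each element of $W$ with probability at least $1/8$ and whose output $A$ satisfies $\E f(A)\le H_1(\emptyset)+qM$.
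\end{claim}

\begin{proof}
\textbf{The procedure for a given schedule.} Fix $\sigma:W\to[J]$. Put $C_j:=\sigma^{-1}(j)$ and $T_j:=\bigcup_{i\ge j}C_i$. Draw independent fair bits $\eta_e$, and let $C'_j:=\{e\in C_j:\eta_e=1\}$. Starting from $A=\emptyset$, visit $C'_1,\dots,C'_J$ in turn, each in increasing order. When visiting $e\in C'_j$, let
\[
h:=D^j_{C'_j\cap(e,n]}V_{j+1}(\cdot,T_{j+1}).
\]
Call $e$ \emph{blocked} if $h(A+e)-h(A)-\theta_j/12>\theta_j$. Skip $e$ if it is blocked. Otherwise toss its coin, and add $e$ to $A$ on heads. By the definition of $D^j_e$,
\[
D^j_eh(A)\ \ge\
\begin{cases}
h(A)+q\theta_j&\text{if $e$ is blocked,}\\
(1-q)h(A)+q\,h(A+e)-q\theta_j/12&\text{if $e$ is tossed.}
\end{cases}
\]
At the start of phase $j$ we have $V_j(A,T_j)\ge P_j(A,C_j,T_{j+1})$, and $C'_j$ is independent of $A$. Chaining these inequalities through the whole run gives
\begin{equation}\label{eq:chain}
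H_1(\emptyset)\ge V_1(\emptyset,W)\ge\E f(A)+\sum_{e\in W}q\theta_{\sigma(e)}\Big(\Pr[e\text{ blocked}]-\tfrac1{12}\Pr[e\text{ tossed}]-\tfrac1{24}\Big).
\end{equation}

\textbf{Nothing is blocked in phase 1.} By subadditivity, $f(B+e)\le f(B)+M$ for all $B\subseteq W\setminus\{e\}$. The function $h$ above is built from $f$ by averages, maxima, subtraction of constants, and operators $D^i_{e'}$ with $e'\ne e$. All subsets of $W$ are feasible, so by (D1) each of these steps preserves the inequality. Hence $h(A+e)-h(A)\le M=\theta_1$.

\textbf{Choosing the schedule.} Now draw the values $\sigma(e)$ independently, with $\Pr[\sigma(e)=j]=x_{ej}$. Let $\beta_{ej}(x)$ be the probability that $e$ is blocked when we force $\sigma(e)=j$ and $\eta_e=1$. This is a polynomial in $x$, and $\beta_{e1}(x)=0$. We have
\begin{equation}\label{eq:tossprob}
\Pr[e\text{ tossed}]=\frac12\sum_jx_{ej}\big(1-\beta_{ej}(x)\big).
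\end{equation}
Averaging \eqref{eq:chain} over $\sigma$, and using that a toss requires $\eta_e=1$, we get
\begin{equation}\label{eq:chain2}
H_1(\emptyset)\ge\E f(A)+\frac q2\sum_{e\in W}\sum_jx_{ej}\theta_j\Big(\beta_{ej}(x)-\frac16\Big).
\end{equation}
Let $\Gamma_e(x)$ be the set of probability vectors $y$ on $[J]$ such that
\[
\sum_jy_j\big(1-\beta_{ej}(x)\big)\ge\frac14\qquad\text{and}\qquad\sum_jy_j\theta_j\Big(\beta_{ej}(x)-\frac16\Big)\ge-\theta_J.
\]
This set is convex, and the map $\Gamma_e$ has a closed graph. To see that it is nonempty, let $j$ be the largest index with $\beta_{ej}(x)\le1/2$, which exists because $\beta_{e1}(x)=0$. If $j=J$, take $y_J=1$. Otherwise take $y_j=y_{j+1}=1/2$. The first sum is then at least $1/4$. Since $\beta_{e,j+1}(x)>1/2$, the second is at least
\[
\frac12\Big(-\frac{\theta_j}6+\frac{\theta_j}2\cdot\frac13\Big)=0.
\]
Kakutani's theorem, applied to $\prod_e\Gamma_e$, gives an $x$ with $x_e\in\Gamma_e(x)$ for every $e\in W$. For this $x$, \eqref{eq:tossprob} is at least $1/8$, and \eqref{eq:chain2} gives $\E f(A)\le H_1(\emptyset)+qn\theta_J/2\le H_1(\emptyset)+qM$.
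\end{proof}

\subsubsection{Step 2: Covering a random half}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Give each $e\in O$ a stack of $\ell$ independent hidden coins, each showing heads with probability $q$. Let $B$ be the set of elements whose stack contains a head. Since $(1-q)^\ell=1/2$, the set $B$ is a uniformly random subset of $O$. So $B$ and $O\setminus B$ have the same distribution, and $f(O)\le2\,\E f(B)$.

Call an element \emph{pending} until it has shown a head or used up its stack. Run $16\ell$ rounds. In each round, apply the procedure of Claim~\ref{claim:toss} to the set of pending elements. Whenever it tosses an element, reveal the next coin of that element's stack. Unrevealed coins are independent of the past, so the guarantees of the claim hold in each round conditionally on the earlier rounds.

The outputs $B_1,\dots,B_{16\ell}$ of the rounds are disjoint. If no element is pending at the end, their union is exactly $B$, and so $f(B)\le\sum_tf(B_t)$.

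A pending element is tossed in each round with conditional probability at least $1/8$, and it stops being pending after at most $\ell$ tosses. It is therefore pending at the end with probability at most
\[
\Pr[\mathrm{Bin}(16\ell,1/8)<\ell]\le\eu^{-\ell/4}\le(2n)^{-30}.
\]
Since $f(B)\le nM$ always holds and $f\ge0$, we conclude that
\[
\frac{f(O)}2\le\E f(B)\le16\ell\big(H_1(\emptyset)+qM\big)+n^2M(2n)^{-30}.
\]
The lemma follows from $q\ell\le1$.
\end{proof}

\subsection{Proofs of the sampling lemmas}

\subsubsection{Transition between phases}

The use of a correlation inequality here follows the transfer step of~\cite{RS26}.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Condition on $U:=I_1\cup I_2$. Each element of $U$ lies in $I_1$ independently with probability $1/2$. For a fixed feasible set $A$ disjoint from $U$, put
\[
Z_A:=\frac{H_j(A)-D^j_{I_1}H_{j+1}(A)}{3q\theta_j},
\]
and put $Z_A:=0$ for all other $A$. By Lemma~\ref{lem:union} it suffices to show that $\Pr[Z_A>x]\le\eu^{-x}$ for $x\ge0$.

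List all pairs $(C,T)$ of disjoint subsets of $U$ with $A\cup C\cup T\in\F$ in nonincreasing order of $P_j(A,C,T)$. The list does not depend on how $U$ is split. Choose the first pair with $T\subseteq I_2$; there is one, since $(\emptyset,\emptyset)$ qualifies. Every pair in the maximum defining $H_j(A)$ also qualifies, so the chosen pair satisfies
\[
H_j(A)\le P_j(A,C,T)=\bar\phi-\frac{q\theta_j|C|}{24}.
\]
Here $\phi(C'):=\big(D^j_{C'}V_{j+1}(\cdot,T)\big)(A)$, and $\bar\phi$ is its average over $C'\subseteq C$. We have $H_{j+1}(A\cup C')\ge V_{j+1}(A\cup C',T)$ for every $C'\subseteq C$. So (D2) and (D1) give
\[
D^j_{I_1}H_{j+1}(A)\ge D^j_{C\cap I_1}H_{j+1}(A)\ge\phi(C\cap I_1).
\]
Consequently $Z_A>x$ implies
\begin{equation}\label{eq:dev}
\phi(C\cap I_1)<\bar\phi-q\theta_j\big(|C|/24+3x\big).
\end{equation}

Condition on a particular pair $(C,T)$ being chosen. This says that $T\subseteq I_2$ and that no earlier pair $(\tilde C,\tilde T)$ has $\tilde T\subseteq I_2$. Given the first condition, the elements of $U\setminus T\supseteq C$ are still split independently and fairly, and the second condition is increasing in $I_1$. By (D2), the event \eqref{eq:dev} is decreasing in $I_1$. By Harris's inequality, its conditional probability is at most its probability under a fair split of $C$. That probability is $0$ if $C=\emptyset$. Otherwise (D2) and McDiarmid's inequality bound it by
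\[
\exp\big(-2(|C|/24+3x)^2/|C|\big)\le\eu^{-x},
\]
where we used $(a+b)^2\ge4ab$.
\end{proof}

\subsubsection{A single phase}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
For every $e\in[n+1]$, let $A^e:=A_j\cup(A_{j+1}\cap[1,e))$ be the accepted set when phase $j$ reaches position $e$, and let
\[
\Phi_e:=D^j_{I_1\cap[e,n]}H_{j+1}(A^e).
\]
Then $\Phi_1=D^j_{I_1}H_{j+1}(A_j)$ and $\Phi_{n+1}=H_{j+1}(A_{j+1})$. For $e\in[n]$ put $g_e:=\Delta^j_e\Psi_{j,e}(A^e)/\theta_j\in[0,1]$. The increment $\Phi_{e+1}-\Phi_e$ equals $-q\theta_jg_e$ if $e\in I_1$. It is at least $\theta_jg_e+\theta_j/12$ if $e$ is accepted in phase $j$, and it is zero in all other cases. A rejected element of $R_j$ has $g_e=0$. Therefore
\begin{equation}\label{eq:telescope}
\Phi_{n+1}-\Phi_1\ge\frac{\theta_j}{12}|A_{j+1}\setminus A_j|+\theta_j\Big(\sum_{e\in R_j}g_e-q\sum_{e\in I_1}g_e\Big).
\end{equation}
We compare both sums with the corresponding sum over the reserve.

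\textbf{Real elements versus the reserve.} Fix the labels of all elements other than $e$. The run up to position $e$ of phase $j$ is the same whether $e\in R_j$ or $e\in R_\infty$, and hence so is $g_e$. The second label is $J$ times as likely as the first. Thus
\begin{equation}\label{eq:switch}
\E\sum_{e\in R_j}g_e=\frac1J\,\E\sum_{e\in R_\infty}g_e\ge4q\,\E\sum_{e\in R_\infty}g_e.
\end{equation}

\textbf{The current sample versus the reserve.} For fixed sets $A,B\subseteq[n]$, define $g^{A,B}_e$ like $g_e$, with $A\cup(B\cap[1,e))$ in place of $A^e$. If that set is infeasible, put $g_e^{A,B}:=0$. Let
\[
Z_{A,B}:=\sum_eg^{A,B}_e\Big(\tfrac12\one[e\in I_1]-2\cdot\one[e\in R_\infty]\Big).
\]
Condition on $I_2$, and reveal the remaining labels from $n$ down to $1$. The number $g=g^{A,B}_e$ is known before the label of $e$ is revealed. The term of $e$ vanishes if $e\in I_2+e^*$. Any other $e$ lies in $I_1$ and in $R_\infty$ with probability $1/4$ each, so the exponential of its term has conditional expectation
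\[
1+\tfrac14\big(\eu^{g/2}+\eu^{-2g}-2\big)\le1.
\]
The inequality holds at $g=0$ and at $g=1$, and hence on $[0,1]$ by convexity. It follows that $\E\,\eu^{Z_{A,B}}\le1$.

View $(A,B)$ as a subset of two disjoint copies of $[n]$, and apply Lemma~\ref{lem:union} to the random pair $(A_j,\,A_{j+1}\setminus A_j)$. This gives
\begin{equation}\label{eq:inout}
\E\sum_{e\in I_1}g_e\le4\,\E\sum_{e\in R_\infty}g_e+2\big(\Lambda\E|A_{j+1}|+2\big).
\end{equation}
Take expectations in \eqref{eq:telescope} and substitute \eqref{eq:switch} and \eqref{eq:inout}.
\end{proof}

\section{Tight Hardness for Stochastic Probing and Prophet Inequality}

In both problems, element $i\in[n]$ has an independent random \emph{outcome} $X_i$ with a known distribution on a finite set $\Omega_i$. The sets $\Omega_i$ are disjoint, and we write $X_S:=\{X_i:i\in S\}$. As in~\cite{RS17}, the objective is a known subadditive function $f$, defined on sets containing at most one outcome of each element. It is \emph{additive} if $f(X_S)=\sum_{i\in S}f(X_i)$. We are also given a downward-closed family $\F$ on $[n]$ of rank at most $r$.

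\begin{defn}[Prophet Inequality]
The outcomes are revealed in a fixed known order. An online algorithm irrevocably accepts or rejects each element, keeps its accepted set $S$ in $\F$, and earns $f(X_S)$. The benchmark is $\E\max_{S\in\F}f(X_S)$.
\end{defn}

\begin{defn}[Stochastic Probing]
We are given a second downward-closed family $\F_{\mathrm{out}}$. A policy probes a set $P\in\F_{\mathrm{out}}$ and earns $\max\{f(X_S):S\subseteq P,\ S\in\F\}$. An adaptive policy sees each probed outcome before choosing the next element. A non-adaptive policy chooses $P$ in advance. The adaptivity gap is the ratio of their optimal expected earnings.
\end{defn}

\begin{theorem}\label{thm:lower}
For every $1\le r\le n$ there is an additive instance of rank at most $r$ on which both the adaptivity gap and the competitive ratio of every online algorithm are $\Omega(L\log(1+r/L))$.
\end{theorem}

\subsection{Construction}

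Let $K:=\lceil\ln^2n\rceil$ and $d:=\min\{r,\lfloor n^{1/4}\rfloor\}$. We identify the root-leaf paths of the $K$-ary tree of depth $d$ with strings $x\in[K]^d$, and write $x_{\le m}$ for the prefix of length $m$. The instance uses the following code, which we construct at the end of the section.

\begin{claim}\label{claim:code}
There are an absolute constant $\gamma$, an alphabet $\Sigma$ with $|\Sigma|\le\sqrt n$, and a map $c$ from strings over $[K]$ of length less than $d$ to $\Sigma$, with the following property. If $x,y\in[K]^d$ first differ at position $s$, then
\[
\sum_{m=s}^{d-1}\frac1m\,\one\big[c(x_{\le m})=c(y_{\le m})\big]\le\frac\gamma L.
\]
\end{claim}

\paragraph{Elements and values.} The elements are the triples $(h,z,a)\in[d]\times\Sigma\times[K]$, and we call $h$ the \emph{depth}. There are at most $n^{3/4}K\le n$ of them, and we pad with worthless elements. An element of depth $h$ has \emph{weight} $w_h:=1/(L+h)$. Independently with probability $1/K$ it is \emph{active}, and its value is its weight. Otherwise its value is $0$. The total weight $w:=\sum_hw_h$ satisfies
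\[
\ln\Big(1+\frac d{L+1}\Big)\le w\le\ln\Big(1+\frac dL\Big).
\]
Hence $w=\Omega(\log(1+r/L))$ and $w/K\le1/L$.

\paragraph{Feasible sets and arrival order.} For $x\in[K]^d$ let
\begin{align*}
\Spine(x)&:=\{(h,c(x_{\le h-1}),x_h):h\in[d]\},\\
\Cat(x)&:=\{(h,c(x_{\le h-1}),a):h\in[d],\ a\in[K]\}.
\end{align*}
The family $\F$ consists of the subsets of spines, and $\F_{\mathrm{out}}$ consists of the subsets of the caterpillars $\Cat(x)$. In the prophet problem, the elements arrive in order of decreasing depth.

Claim~\ref{claim:code} has the following consequence.
\begin{quote}
$(*)$\quad If $x$ and $y$ first differ at position $s$, then the elements of $\Cat(x)\cap\Spine(y)$ of depth greater than $s$ have total weight at most $\gamma/L$.
\end{quote}
Indeed, there is at most one such element at each depth $m+1>s$. It exists only if $c(x_{\le m})=c(y_{\le m})$, and its weight is less than $1/m$.

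\subsection{Proof of Theorem~\ref{thm:lower}}

The theorem follows by dividing the bounds in the next two lemmas.

\begin{lemma}[Completeness]
The best adaptive policy and the prophet each earn at least $(1-1/\eu)w$ in expectation.
\end{lemma}

\begin{proof}
Having chosen $x_{\le h-1}$, probe the $K$ elements $(h,c(x_{\le h-1}),a)$. Let $x_h$ be the index of an active one if there is any, and arbitrary otherwise. These elements have not been probed before, so one of them is active with probability at least $1-1/\eu$. The policy probes $\Cat(x)$ and selects $\Spine(x)$. The prophet can select the same set.
\end{proof}

\begin{lemma}[Soundness]
Every non-adaptive policy and every online algorithm earns at most $(\gamma+2)/L$ in expectation.
\end{lemma}

\begin{proof}
\textbf{Non-adaptive policies.} Suppose that the policy probes a subset of $\Cat(x)$. After seeing the values it selects a subset of some $\Spine(y)$. If $y\ne x$, let $s$ be the first position where they differ. The selected elements of depth less than $s$ lie on $\Spine(x)$. The one of depth $s$ has weight at most $1/L$. By $(*)$, the deeper ones have total weight at most $\gamma/L$. So for every $y$, the policy earns at most $(\gamma+1)/L$ plus the value of $\Spine(x)$. The latter has expectation $w/K\le1/L$.

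\textbf{Online algorithms.} Consider the first moment, if any, at which the accepted set $A$ has weight greater than $\gamma/L$. Up to and including that moment, the algorithm earns at most $(\gamma+1)/L$. Let $h$ be the depth of the last accepted element, so that all elements of $A$ have depth at least $h$. Fix an $x$, depending only on $A$, with $A\subseteq\Spine(x)$.

By $(*)$, every $y$ with $A\subseteq\Spine(y)$ agrees with $x$ on the first $h-1$ positions. A spine has one element of each depth, so all later acceptances have depth less than $h$. They therefore lie on $\Spine(x)$. None of these elements has arrived yet, so their conditional expected value is at most $w/K\le1/L$.
\end{proof}

It remains to construct the code.

\begin{proof}[Proof of Claim~\ref{claim:code}]
Let $I:=\lfloor\frac12\log_2\ln n\rfloor$, and for $0\le i\le I$ let $Q_i:=\lfloor n^{2^{-i}/4}\rfloor$. For large $n$,
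\[
\prod_iQ_i\le\sqrt n,\qquad16^i\le\ln^2n,\qquad\ln Q_i\ge\frac{2^{-i}\ln n}5\ge\frac{\sqrt{\ln n}}5,\qquad\ln K\le3\ln\ln n.
\]
For each $m<d$ and each $i$, choose an independent uniformly random function $g_{m,i}:[K]^{\lfloor m/16^i\rfloor}\to[Q_i]$. For a string $u$ of length $m$, let
\[
c(u):=\big(g_{m,i}(u_{\le\lfloor m/16^i\rfloor})\big)_{0\le i\le I}.
\]

\textbf{One window and one component.} Let \emph{window} $t$ consist of the integers $m<d$ in $[2^t,2^{t+1})$. Fix $t$ and $i$ with $\lambda:=2^{t-4i}\ge1$, and fix two strings in $[K]^{2\lambda}$. Call $m$ in window $t$ an \emph{$i$-collision} if their prefixes of length $\lfloor m/16^i\rfloor$ are different but have the same image under $g_{m,i}$. These events are independent over $m$, and each has probability at most $1/Q_i$.

Put $b:=12\lambda\ln K/\ln Q_i$ and $b':=\lfloor b\rfloor+1$. Then $\eu2^t/b'\le16^i\ln Q_i\le\ln^3n\le\sqrt{Q_i}$. So the probability of more than $b$ such collisions is at most
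\[
\binom{2^t}{b'}Q_i^{-b'}\le\Big(\frac{\eu2^t}{b'Q_i}\Big)^{b'}\le Q_i^{-b/2}=K^{-6\lambda}.
\]
There are $K^{4\lambda}$ pairs of strings, so some pair fails with probability at most $K^{-2}$. There are fewer than $K^2$ choices of $(t,i)$. We can therefore fix the functions so that no pair fails for any $(t,i)$. For every pair, the sum of $1/m$ over the $i$-collisions in window $t$ is then at most
\begin{equation}\label{eq:window}
\frac b{2^t}=\frac{12\cdot16^{-i}\ln K}{\ln Q_i}\le\frac{180\cdot8^{-i}}L.
\end{equation}
This applies to strings of length $d$ after truncating or padding them to length $2\lambda$.

\textbf{Summing over windows.} Let $x$ and $y$ first differ at $s$, and put $t_0:=\lfloor\log_2s\rfloor$. Set $i(t_0):=0$, and for $t>t_0$ set $i(t):=\min\{I,\lfloor(t-t_0-1)/4\rfloor\}$. Every $m\ge s$ in window $t$ satisfies $\lfloor m/16^{i(t)}\rfloor\ge s$. Thus $c(x_{\le m})=c(y_{\le m})$ implies that $m$ is an $i(t)$-collision. By \eqref{eq:window}, the sum in the claim is at most
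\[
\frac{180}L\Big(1+4\sum_{i\ge0}8^{-i}+8^{-I}\log_2n\Big)=O(1/L),
\]
because $8^{-I}\le8(\ln n)^{-3/2}$.
\end{proof}

\section{Matching Upper Bounds for Subadditive Objectives}

\begin{theorem}\label{thm:upper}
For every subadditive objective and every downward-closed $\F$ of rank at most $r$, the adaptivity gap is $O(L\log(1+r/L))$, and there is an online algorithm for Prophet Inequality with competitive ratio $O(L\log(1+r/L))$.
\end{theorem}

We treat the two problems together. A \emph{weak policy} is a non-adaptive policy in the first problem and an online algorithm in the second, and it may be randomized. Let $B$ be the optimal expected earning of a weak policy. We may assume $B>0$, since otherwise the benchmark is also $0$.

Let $Y$ be an independent copy of $X$. For probing, let $i_1,\dots,i_m$ be the elements that an optimal deterministic adaptive policy probes on $Y$. For the prophet problem with arrival order $1,\dots,n$, let $m:=n$ and $i_t:=n+1-t$. In both cases, whether $i_t$ exists and which element it is are determined by $Y_{i_1},\dots,Y_{i_{t-1}}$. With $P:=\{i_1,\dots,i_m\}$, the benchmark is
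\[
\E\max\{f(Y_S):S\subseteq P,\ S\in\F\}.
\]
A weak policy can draw $Y$ privately and then inspect the real outcomes in the order $X_{i_m},\dots,X_{i_1}$. We call a set of outcomes \emph{feasible} if they belong to distinct elements that form a set in $\F$.

\subsection{Binary Objectives}

The next lemma combines the greedy rule of~\cite{Rub16} with an exponential moment of base $\ln n$, the scale also used in~\cite{Zha26}.

\begin{lemma}\label{lem:binary}
Let $\G$ be a nonempty downward-closed family of feasible outcome sets, and let $k$ be the largest size of a member of $\G$ contained in $Y_P$. Some weak policy selects a member $A$ of $\G$ with $\E k\le2L\cdot\E|A|+2$.
\end{lemma}

\begin{proof}
For $A\in\G$ containing no outcome of $i_1,\dots,i_t$, let
\[
\rho_t(A):=\max\big\{|T|:\ T\subseteq\{Y_{i_1},\dots,Y_{i_t}\},\ A\cup T\in\G\big\}.
\]
Call $\omega\in\Omega_{i_t}$ \emph{good for $(t,A)$} if $A+\omega\in\G$ and $\rho_{t-1}(A+\omega)=\rho_{t-1}(A)$. If $A\notin\G$, no outcome is good. Let $\xi_t(A)$ indicate that $Y_{i_t}$ is good, and let $\mu_t(A)$ be the probability that a fresh outcome of $i_t$ is good. Since $\G$ is downward-closed, $\rho_t(A)=\rho_{t-1}(A)+\xi_t(A)$ for $A\in\G$.

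The policy starts with $A_m:=\emptyset$. For $t=m,\dots,1$, it sets $A_{t-1}:=A_t+X_{i_t}$ if $X_{i_t}$ is good for $(t,A_t)$, and $A_{t-1}:=A_t$ otherwise. It selects $A_0$. In both cases $\rho_{t-1}(A_{t-1})=\rho_{t-1}(A_t)$. Also, $X_{i_t}$ is fresh given $Y$ and $A_t$. Hence
\begin{equation}\label{eq:two}
k=\rho_m(\emptyset)=\sum_t\xi_t(A_t),\qquad\E|A_0|=\E\sum_t\mu_t(A_t).
\end{equation}
Let $\lambda:=\ln\ln n$. For fixed $D\subseteq[n]$, put $A^D_t:=X_{D\setminus\{i_1,\dots,i_t\}}$ and
\[
Z_D:=\sum_{t\le m}\Big(\lambda\,\xi_t(A_t^D)-(\eu^\lambda-1)\,\mu_t(A_t^D)\Big).
\]
Condition on $X$ and reveal $Y_{i_1},Y_{i_2},\dots$ in order. The set of outcomes that are good for $(t,A^D_t)$ is known before $Y_{i_t}$ is revealed. Since $1+(\eu^\lambda-1)\mu\le\exp((\eu^\lambda-1)\mu)$, we get $\E\,\eu^{Z_D}\le1$.

When $D$ is the set of elements that the policy selects, $A^D_t=A_t$ for all $t$. Lemma~\ref{lem:union} and \eqref{eq:two} therefore give
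\[
\lambda\,\E k\le(\eu^\lambda-1+\ln n)\,\E|A_0|+2\le2\ln n\cdot\E|A_0|+2.
\]
Divide by $\lambda\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

Put $\tau:=2B$. An outcome $\omega$ is \emph{large} if $\{\omega\}$ is feasible and $f(\omega)>\tau$. By subadditivity we may bound separately the large outcomes and the other outcomes selected by the benchmark.

\textbf{Large outcomes.} This step is standard. Let $c_i:=\E[f(X_i)\one[X_i\text{ is large}]]$. Fix any possible value of $P$, and consider the weak policy that selects the first large outcome in $P$. It earns at most $B$, so $P$ contains a large outcome with probability at most $1/2$. By independence the policy then earns at least $\frac12\sum_{i\in P}c_i$, and so $\sum_{i\in P}c_i\le2B$.

The event $i\in P$ is independent of $Y_i$. Hence large outcomes contribute at most $\E\sum_{i\in P}c_i\le2B$ to the benchmark.

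\textbf{Other outcomes.} Let $N:=\max\{0,\lceil\log_2(r/L)\rceil\}$ and $p_j:=2^{-j}\tau$. Following~\cite{Dob07,RS17}, let $\G_j$ be the family of feasible outcome sets $T$ such that $f(T')\ge p_j|T'|$ for all $T'\subseteq T$. This family is downward-closed. Let $k_j$ be the largest size of a member of $\G_j$ contained in $Y_P$. The policy of Lemma~\ref{lem:binary} for $\G_j$ earns at least $p_j\E|A|$, so
\begin{equation}\label{eq:price}
p_j\,\E k_j\le2LB+2p_j.
\end{equation}

Let $S\subseteq Y_P$ be feasible and contain no large outcome. For $0\le j\le N$, let $u_j$ be the maximum of $f(T)-p_j|T|$ over $T\subseteq S$, attained at $T_j$. For $T'\subseteq T_j$, subadditivity and the optimality of $T_j$ give
\[
f(T')\ge f(T_j)-f(T_j\setminus T')\ge p_j|T'|.
\]
So $T_j\in\G_j$ and $|T_j|\le k_j$. Furthermore:
\begin{itemize}
\item $u_0=0$, because $S$ has no large outcome;
\item $u_{j-1}\ge f(T_j)-2p_j|T_j|=u_j-p_j|T_j|$ for $j\ge1$;
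\item $u_N\ge f(S)-p_Nr$, and $p_Nr\le\tau\min\{r,L\}$.
\end{itemize}
Combining these, $f(S)\le\tau\min\{r,L\}+\sum_{j=1}^Np_jk_j$.

Take expectations, apply \eqref{eq:price} with $\sum_{j\ge1}p_j\le2B$, and add the large outcomes. The benchmark is at most
\[
\big(6+2\min\{r,L\}+2LN\big)B=O\big(L\log(1+r/L)\big)\cdot B,
\]
which proves the theorem.\qed

\end{document}
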